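\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\rd}{\mathrm{d}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title[Pole Solutions Attract All Flame Fronts]{Pole Solutions Attract All Flame Fronts of the Michelson--Sivashinsky Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every spatially periodic solution of the Michelson--Sivashinsky equation is shown to approach a finite-dimensional manifold of pole solutions exponentially fast, and to propagate with one of finitely many explicit speeds. This yields the optimal bound for the flame speed, uniformly in the channel width, and the exact dimension of the global attractor. The single-cusp front with the maximal number of poles is nonlinearly stable in the scaling-critical Sobolev space. As an application, expanding flames are shown not to self-accelerate in the absence of noise.
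\end{abstract}

\maketitle

\section{Introduction and Main Results}

This paper is concerned with the long-time behavior of solutions to the Michelson--Sivashinsky equation
\begin{equation}\label{MS}
\phi_t+\tfrac12\phi_x^2=\nu\phi_{xx}+\Lambda\phi,\quad t>0,\qquad \phi(0)=\phi^0,
\end{equation}
on $\T=\R/2\pi\Z$, where $\Lambda$ is the Fourier multiplier with symbol $|m|$. The graph of $\phi(t)$ describes a premixed flame front subject to the Darrieus--Landau instability \cite{Si77,MS77}. The parameter $\nu>0$ is the ratio of the neutral wavelength to the width of the channel, and the spatial mean of $\frac12\phi_x^2$ is the gain in flame speed due to wrinkling.

Equation \eqref{MS} has exact solutions whose slope is a finite sum of moving complex poles \cite{LC82,TFH85}. Thual, Frisch, and H\'enon \cite{TFH85} found that the poles tend to align vertically and then form a steady front with a single cusp. The speed of such a front stays bounded as $\nu\to0$. Further steady pole solutions are studied in \cite{Re87,GM03,De06}. Vaynblat and Matalon \cite{VM00} determined eigenvalues and eigenfunctions of the linearization at the single-cusp fronts and concluded that only the one with the maximal number of poles is linearly stable.

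Pole solutions require very special initial values, and whether they describe \emph{arbitrary} fronts has long been debated. Computations in wide channels show a persistent creation of new cusps \cite{GS90}, and computations for expanding flames show self-acceleration \cite{FSF94}. Both effects have been attributed to noise \cite{Jo89,KOP96,OGKP97}. The closest rigorous result on general data that we know is due to Granero-Belinch\'on and Hunter \cite{GH15}, who obtained a compact attractor for a class of equations containing \eqref{MS}, with bounds that deteriorate as $\nu\to0$. To our knowledge, it was open whether general solutions approach pole solutions, and whether their speed is bounded independently of the channel width. For the analogous bound in the Kuramoto--Sivashinsky equation, see \cite{Ot09}.

We answer both questions affirmatively. Our argument has a parallel in the stability theory for non-isolated equilibria of Matioc and Walker \cite{MW26}, which builds on work of Pr\"uss, Simonett, and Zacher \cite{PSZ09}. There, a solution is split into a coordinate along a finite-dimensional manifold and an exponentially damped normal part. The coordinate converges because its derivative is controlled by the normal part. A similar mechanism appears here globally, with the manifolds of pole solutions in place of the manifold of equilibria. The new observation that makes this possible is that the Hopf--Cole transform of \emph{any} solution satisfies a triangular system in Fourier space with constant diagonal. The same structure allows us to apply the main result of \cite{MW26} to the single-cusp fronts.

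\medskip

Throughout, $\langle v\rangle$ is the mean of $v$ over $\T$, $\hat v_m:=\langle ve^{-imx}\rangle$, and $\|v\|^2:=\langle|v|^2\rangle$. By $\sH^s$ we denote the real-valued elements of $H^s(\T)$ with mean zero. We put
\[
\sigma_m:=m-\nu m^2,\qquad V_m:=2\nu\sigma_m=2\nu m(1-\nu m)\le\tfrac12 .
\]

\subsection*{Long-Time Behavior of Arbitrary Fronts}

The slope $u:=\phi_x$ solves
\begin{equation}\label{U}
u'=Au+f(u),\qquad A:=\nu\partial_x^2+\Lambda,\qquad f(u):=-\tfrac12(u^2)_x,
\end{equation}
and the front is recovered from $\frac{\rd}{\rd t}\langle\phi\rangle=-\frac12\|u\|^2$. The space $\sH^{-1/2}$ is critical for the scaling of the viscous Burgers equation. We record the well-posedness of \eqref{U} in this space.

\begin{thm}\label{T0}
For each $u^0\in\sH^{-1/2}$, problem \eqref{U} has a global solution $u\in{\rm C}([0,\infty),\sH^{-1/2})$ with $u(0)=u^0$, which is unique in the class of Proposition~\ref{MW} and smooth for $t>0$. The solutions form a continuous semiflow on $\sH^0$, and for each $k\in\N$ the norm $\|u(t+1)\|_{H^k}$ is bounded in terms of $\|u(t)\|$.
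\end{thm}

Local existence and uniqueness follow from \cite[Theorem~1.5]{MW26}, see \eqref{spaces} below. The remaining assertions follow, as for the viscous Burgers equation, by parabolic bootstrapping from the energy inequality
\begin{equation}\label{energy}
\frac{\rd}{\rd t}\|u\|^2=2\sum_{m\in\Z}\sigma_{|m|}|\hat u_m|^2\le\frac1{2\nu}\|u\|^2 .
\end{equation}
Interpolation gives $\|u(t)\|^2=O(t^{-1/2})$ as $t\to0$. Hence \eqref{MS} has a global solution for each $\phi^0\in H^{1/2}(\T)$.

Let $\cP_N$ be the space of real trigonometric polynomials of degree at most $N$. The \emph{pole manifold}
\[
\cM_N:=\{-2\nu\psi_x/\psi\,:\,\psi\in\cP_N,\ \psi>0\}
\]
is smooth and has dimension $2N$. By the Fej\'er--Riesz theorem, it consists of the functions
\begin{equation}\label{poles}
u(x)=-2\nu\sum_{j=1}^{N'}\frac{\sin(x-x_j)}{\cosh y_j-\cos(x-x_j)},\qquad x_j\in\T,\quad y_j>0,\quad 0\le N'\le N .
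\end{equation}

\begin{thm}\label{T1}
Let $\nu>0$ and $\phi^0\in H^{1/2}(\T)$. Then there is an integer $N\in[0,1/\nu]$ with the following properties.
\begin{itemize}
\item[(a)] Uniformly in $x\in\T$,
\[
\phi(t,x)=-V_Nt+O(\log t),\qquad t\to\infty .
\]
The error is $O(1)$ if $1/\nu\notin\N$. In particular,
\begin{equation}\label{speed}
\lim_{t\to\infty}\frac1t\int_0^t\|u(s)\|^2\,\rd s=4\nu N(1-\nu N)\le1 .
\end{equation}
\item[(b)] There are $\omega>0$ and constants $C_k$, $k\in\N$, such that
\[
\operatorname{dist}_{H^k}(u(t),\cM_N)\le C_ke^{-\omega t},\qquad t\ge1 .
\]
\end{itemize}
Each of the speeds $V_m$ with $0\le m\le1/\nu$ is attained by some solution.
\end{thm}

Let $n:=\lceil1/\nu\rceil-1$ be the number of integers $m\ge1$ with $\sigma_m>0$, that is, the number of wave numbers at which the flat front is unstable.

\begin{thm}\label{T2}
For each $\nu>0$, the semiflow on $\sH^0$ has a compact global attractor $\cA$. It satisfies $\cA\subset\cM_n$ and contains a neighborhood of $0$ in $\cM_n$. Its Hausdorff and box-counting dimensions are both equal to $2n$.
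\end{thm}

Both theorems are proved in Section~\ref{S3}.

\begin{rem}
{\bf (i)} The bound \eqref{speed} is attained whenever $1/\nu$ is an even integer. The constants in the error terms depend on $\nu$ and $\phi^0$, so long transients are not excluded.

\noindent{\bf (ii)} By Theorem~\ref{T2}, every steady, time-periodic, or bounded entire solution of \eqref{U} is a pole solution with fewer than $1/\nu$ pairs of poles.
\end{rem}

\subsection*{Stability of the Single-Cusp Fronts}

Assume that $0<\nu<1$ and that $1/\nu$ is not an odd integer. Let $N_*\ge1$ be the integer with
\begin{equation}\label{Nstar}
2N_*-1<1/\nu<2N_*+1 .
\end{equation}
Since $\sigma_m-\sigma_N=(m-N)(1-\nu(m+N))$, this is the unique maximizer of $m\mapsto\sigma_m$. As shown in \cite{TFH85} and recalled in Section~\ref{S4}, there is a unique equilibrium $u_*$ of \eqref{U} of the form \eqref{poles} with $N'=N_*$, all $x_j=0$, and distinct $y_j$. Its translates form a circle of equilibria.

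\begin{thm}\label{T3}
Under these assumptions, $u_*$ is stable in $\sH^{-1/2}$. Moreover, there are $\delta,\omega,K>0$ such that, whenever $\|u^0-u_*\|_{H^{-1/2}}<\delta$, some translate $\tilde u=u_*(\cdot-x_\infty)$ satisfies
\[
\|u(t)-\tilde u\|_{H^{-1/2}}+t^{3/8}\|u(t)-\tilde u\|_{H^{1/4}}\le Ke^{-\omega t}\|u^0-u_*\|_{H^{-1/2}},\qquad t>0 .
\]
\end{thm}

The proof is given in Section~\ref{S4}. In Section~\ref{S5} we rule out self-acceleration of expanding flames and show that the maximal speed $V_{N_*}$ is selected on an open set of data.

\begin{rem}
We do not prove that a generic solution converges to a translate of $u_*$. Theorem~\ref{T2} identifies the dynamics on the attractor with a system of $2n$ ordinary differential equations, but the global alignment of the poles in that system remains open.
\end{rem}

\section{A Triangular System}\label{S2}

In view of Example~\ref{Ex1} we allow time-dependent coefficients. Let $a,d$ be positive continuous functions on an interval $J$, and let $w$ be a smooth real solution of
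\begin{equation}\label{W}
w_t=d(w_{xx}+w_x^2)+a\Lambda w\qquad\text{on }J\times\T .
\end{equation}
Problem \eqref{MS} corresponds to $a=1$, $d=\nu$, and $w=-\phi/(2\nu)$. The mean $h:=\langle w\rangle$ is nondecreasing, since
\begin{equation}\label{h}
h'=d\,\|w_x\|^2 .
\end{equation}
The Hopf--Cole transform $\psi:=e^w$ solves
\[
\psi_t=F(\psi):=d\,\psi_{xx}+a\,\psi\Lambda\log\psi .
\]
For every smooth $v$, real or complex,
\begin{equation}\label{split}
\Lambda v=-iv_x+2\sum_{k\ge1}k\,\hat v_{-k}\,e^{-ikx}.
\end{equation}
We apply this to $v=w$ and use $\psi w_x=\psi_x$ to get
\begin{equation}\label{F}
F(\psi)=d\,\psi_{xx}-ia\,\psi_x+\psi\sum_{k\ge1}b_ke^{-ikx},\qquad b_k:=2ak\,\hat w_{-k}.
\end{equation}
The last sum contains only negative frequencies. Consequently,
\begin{equation}\label{tri}
\hat\psi_m'=(am-dm^2)\hat\psi_m+\sum_{k\ge1}b_k\hat\psi_{m+k},\qquad m\in\Z .
\end{equation}
The solution enters the coefficients of this system only above the diagonal. For an integer $M\ge0$ and $\rho\ge0$ we set
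\[
|\psi|_{M,\rho}:=\Big(\sum_{m\ge M}e^{2m\rho}|\hat\psi_m|^2\Big)^{1/2},\qquad \beta_\rho:=\sum_{k\ge1}|b_k|e^{-k\rho}.
\]

\begin{lemma}\label{L1}
Let $[s,t]\subset J$, let $\rho\in H^1((s,t))$ be nonnegative, and put
\[
\mu:=\sup_{m\ge M}\big((a+\rho')m-dm^2\big).
\]
If $|\psi(s)|_{M,\rho(s)}<\infty$, then
\[
|\psi(t)|_{M,\rho(t)}\le|\psi(s)|_{M,\rho(s)}\exp\int_s^t\big(\mu(\tau)+\beta_{\rho(\tau)}(\tau)\big)\,\rd\tau .
\]
\end{lemma}

\begin{proof}
By \eqref{tri}, the sequence $\zeta:=(\hat\psi_m)_{m\ge M}$ solves
\[
\zeta(t)=U(t,s)\zeta(s)+\int_s^tU(t,\tau)\mathcal B(\tau)\zeta(\tau)\,\rd\tau
\]
in $\ell_2$. Here $U(t,\tau)$ is diagonal with entries $\exp\int_\tau^t(am-dm^2)$, and $(\mathcal B\zeta)_m=\sum_{k\ge1}b_k\zeta_{m+k}$. Both operators are bounded on $\ell_2$, uniformly on $[s,t]$. Hence $\zeta(t)$ is the sum of the series obtained by iterating this identity.

In the weighted norms, $U(t,\tau)$ has norm at most $\exp\int_\tau^t\mu$ from $|\cdot|_{M,\rho(\tau)}$ to $|\cdot|_{M,\rho(t)}$. Young's inequality gives $|\mathcal B\zeta|_{M,\rho}\le\beta_\rho|\zeta|_{M,\rho}$. Thus the $j$-th term of the series has weighted norm at most
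\[
|\psi(s)|_{M,\rho(s)}\exp\Big(\int_s^t\mu\Big)\frac1{j!}\Big(\int_s^t\beta_\rho\Big)^j .
\]
Summation over $j$ completes the proof.
\end{proof}

In particular, if $\psi(s)\in\cP_N$, then $\psi(t)\in\cP_N$ for $t\ge s$. This is the known invariance of $\cM_N$. For general data, the coupling terms can be absorbed by means of \eqref{h}.

\begin{lemma}\label{L2}
Let $\rho$ be as in Lemma~\ref{L1} with $\rho(s)=0$, and assume that
\[
I:=\int_s^t\Big(\frac{(a+\rho')^2}{4d}+\frac{a^2}{d\,(e^{2\rho}-1)}\Big)\,\rd\tau<\infty .
\]
Then
\[
h(t)\le\log|\psi(t)|_{0,\rho(t)}\le2\max_\T w(s)-h(s)+2I .
\]
\end{lemma}

\begin{proof}
Put $Z:=\log|\psi(t)|_{0,\rho(t)}$. Jensen's inequality gives $h(t)\le\log\hat\psi_0(t)\le Z$. Since $w$ is real, $\sum_k|b_k|^2=2a^2\|w_x\|^2$. By the Cauchy--Schwarz inequality and \eqref{h},
\[
\beta_\rho\le\frac{\sqrt2\,a\|w_x\|}{(e^{2\rho}-1)^{1/2}}\le\frac{h'}2+\frac{a^2}{d\,(e^{2\rho}-1)} .
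\]
Moreover, $\mu\le(a+\rho')^2/(4d)$ and $|\psi(s)|_{0,0}\le\max\psi(s)$. Lemma~\ref{L1} with $M=0$ therefore shows that $Z$ is finite and
\[
Z\le\max w(s)+I+\tfrac12\big(h(t)-h(s)\big)\le\max w(s)+I+\tfrac12\big(Z-h(s)\big).
\]
The claim follows.
\end{proof}

As a first consequence we obtain an absorbing ball for \eqref{U}. Its existence is not new, see \cite{Go94,GH15}, but the proof is now short.

\begin{prop}\label{P1}
There is $c=c(\nu)$ such that all solutions of \eqref{U} satisfy
\[
\|u(s+j)\|\le c+2^{-j}\|u(s)\|,\qquad j\in\N,
\]
whenever $u(s)\in\sH^0$.
\end{prop}

\begin{proof}
By continuity we may assume that $u(s)$ is smooth. Apply Lemma~\ref{L2} with $t=s+1$ and $\rho(\tau)=(\tau-s)^{2/3}$. Then $I$ is finite and depends only on $\nu$. Since $h'=\|u\|^2/(4\nu)$ and $\max w-h\le2\pi\|w_x\|$, we obtain
\[
\int_s^{s+1}\|u\|^2\,\rd\tau\le c_1\big(1+\|u(s)\|\big).
\]
Together with \eqref{energy}, this gives $\|u(s+1)\|^2\le c_2(1+\|u(s)\|)$. Hence
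\[
\|u(s+1)\|\le\tfrac12\big(c_2+1+\|u(s)\|\big),
\]
and we iterate.
\end{proof}

\section{Proof of Theorem~\ref{T1} and Theorem~\ref{T2}}\label{S3}

In this section and the next, $a=1$, $d=\nu$, and $\psi=e^{-\phi/(2\nu)}$. We write $T_m(t):=|\psi(t)|_{m,0}$.

Suppose that $u$ is bounded in every $H^k$ on some time interval. Then, on that interval, $B:=\sup\beta_0<\infty$ and
\begin{equation}\label{comp}
C^{-1}\hat\psi_0\le\psi\le C\hat\psi_0,\qquad e^h\le\hat\psi_0\le Ce^h,\qquad \|\psi\|_{H^k}\le C_k\hat\psi_0 .
\end{equation}
Moreover, \eqref{tri} and Lemma~\ref{L1} with $\rho=0$ yield
\begin{align}
|\hat\psi_m'-\sigma_m\hat\psi_m|&\le BT_{m+1},\label{drift}\\
T_m(t)&\le T_m(s)\exp\Big(\big(B+\sup_{j\ge m}\sigma_j\big)(t-s)\Big),\qquad s\le t .\label{tail}
\end{align}

\begin{proof}[Proof of Theorem~\ref{T1}]
After a shift in time we may assume that $\phi^0$ is smooth. By Theorem~\ref{T0} and Proposition~\ref{P1}, the estimates \eqref{comp}--\eqref{tail} then hold on $[0,\infty)$. We proceed in four steps.

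\medskip
\noindent{\bf (i)} We first identify $N$. The exponents
\[
\lambda_m:=\limsup_{t\to\infty}\frac1t\log T_m(t),\qquad m\ge0,
\]
are nonincreasing in $m$. By \eqref{tail}, $\lambda_0<\infty$ and $\lambda_m\to-\infty$. Since $T_0(t)\ge e^{h(t)}\ge e^{h(0)}$, we also have $\lambda:=\lambda_0\ge0$. Define
\[
N:=\max\{m\,:\,\lambda_m=\lambda\},
\]
and fix $\lambda'\in(\lambda_{N+1},\lambda)$ with $\lambda'\ne\sigma_N$. Then
\begin{equation}\label{normal}
T_{N+1}(t)\le Ce^{\lambda't},\qquad t\ge0 .
\end{equation}

By \eqref{drift}, the derivative of $e^{-\sigma_Nt}\hat\psi_N$ is $O(e^{(\lambda'-\sigma_N)t})$. Integrate it from $0$ if $\sigma_N<\lambda'$, and from $\infty$ if $\sigma_N>\lambda'$. In both cases there is $\ell\in\C$ with
\begin{equation}\label{ell}
\hat\psi_N(t)=\ell e^{\sigma_Nt}+O(e^{\lambda't}).
\end{equation}
Since $|\hat\psi_N|\le T_N\le|\hat\psi_N|+T_{N+1}$, the exponent of $|\hat\psi_N|$ is $\lambda>\lambda'$. This forces $\ell\ne0$ and $\sigma_N=\lambda$. In particular $\sigma_N\ge0$, that is, $N\le1/\nu$. Positivity of $\psi$ gives $\hat\psi_0\ge|\hat\psi_N|$, whence
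\begin{equation}\label{lower}
\hat\psi_0(t)\ge ce^{\lambda t},\qquad t\ge0,
\end{equation}
for some $c>0$.

\medskip
\noindent{\bf (ii)} For $0\le m\le N$, let $p_m$ be the number of integers $j$ with $m\le j<N$ and $\sigma_j=\lambda$. We claim that
\begin{equation}\label{upper}
T_m(t)\le Ct^{p_m}e^{\lambda t},\qquad t\ge1 .
\end{equation}
For $m=N$ this follows from \eqref{normal} and \eqref{ell}. Assume it for $m+1$. If $\sigma_m\le\lambda$, forward integration of \eqref{drift} gives \eqref{upper}, with an additional factor $t$ arising only if $\sigma_m=\lambda$. If $\sigma_m>\lambda$, integration from $\infty$ gives
\[
\hat\psi_m(t)=\ell_me^{\sigma_mt}+O(t^{p_{m+1}}e^{\lambda t}),
\]
and $\ell_m=0$ because $\lambda_m=\lambda$. This proves \eqref{upper}.

For $j\ne N$, the equality $\sigma_j=\sigma_N$ means $j+N=1/\nu$. Hence $p_0\le1$, and $p_0=0$ if $1/\nu\notin\N$. By \eqref{comp}, \eqref{lower}, and \eqref{upper},
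\[
C^{-1}e^{\sigma_Nt}\le\psi(t,x)\le Ct^{p_0}e^{\sigma_Nt},\qquad t\ge1 .
\]
Since $\phi=-2\nu\log\psi$ and $\frac{\rd}{\rd t}\langle\phi\rangle=-\frac12\|u\|^2$, assertion (a) follows.

\medskip
\noindent{\bf (iii)} Write $\psi=p+r$, where $p\in\cP_N$ is the Fourier truncation of $\psi$. With $2\omega:=\lambda-\lambda'$, the estimates \eqref{normal} and \eqref{lower} give
\[
\|r\|=\sqrt2\,T_{N+1}\le Ce^{-2\omega t}\hat\psi_0 .
\]
Interpolation with the $H^{2k}$-bound in \eqref{comp} yields $\|r\|_{H^k}\le C_ke^{-\omega t}\hat\psi_0$ for all $k$. For large $t$ we therefore have $p\ge\psi/2>0$, so that $-2\nu p_x/p\in\cM_N$. Moreover,
\[
u+2\nu p_x/p=2\nu\,\partial_x\log(1-r/\psi)=O(e^{-\omega t})\quad\text{in each }H^k .
\]
This proves (b).

\medskip
\noindent{\bf (iv)} The flat front has speed $V_0$. For $1\le m\le1/\nu$, take $\psi(0)=2+\cos mx$. The solution is $2\pi/m$-periodic and stays in $\cP_m$. Among the nonnegative frequencies, only $0$ and $m$ are present, so $N\in\{0,m\}$ by \eqref{ell}. Moreover, $\hat\psi_m=\frac12e^{\sigma_mt}$. If $N=0$, then $\lambda_1<\lambda=\sigma_0=0$, which contradicts $\lambda_1=\sigma_m\ge0$. Hence $N=m$.
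\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
By Proposition~\ref{P1}, \eqref{energy}, and Theorem~\ref{T0}, the semiflow has a compact absorbing set. Hence it has a compact global attractor $\cA$, which is the union of all bounded entire orbits, see \cite[Chapter~I]{Te97}. The set $\cA$ is bounded in every $H^k$.

Consider an entire orbit in $\cA$. Then \eqref{comp}--\eqref{tail} hold on $\R$. Choose $M$ with $B+\sup_{j\ge M}\sigma_j\le-1$. As $h$ is nondecreasing,
\[
T_M(t)\le e^{-(t-s)}T_M(s)\le Ce^{-(t-s)}e^{h(t)},\qquad s\le t .
\]
Letting $s\to-\infty$ gives $T_M\equiv0$. Let $N$ be the largest index with $\hat\psi_N\not\equiv0$. By \eqref{drift}, $\hat\psi_N=\ell e^{\sigma_Nt}$ with $\ell\ne0$.

Suppose that $N\ge1$ and $\sigma_N\le0$. Then $|\ell|\le|\hat\psi_N(s)|\le Ce^{h(s)}$ for $s\le0$. Thus $h$ is bounded on $(-\infty,0]$, and \eqref{h} provides times $s_j\to-\infty$ with $\|u(s_j)\|\to0$. It follows that $e^{-h(s_j)}\psi(s_j)\to1$ uniformly, so $e^{-h(s_j)}\hat\psi_N(s_j)\to0$. This contradicts
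\[
e^{-h(s_j)}|\hat\psi_N(s_j)|\ge e^{-h(0)}|\ell| .
\]
Therefore $N\le n$, and $\cA\subset\cM_n$.

The map $u\mapsto p:=\psi/\hat\psi_0$ is a global chart of $\cM_n$. It is continuous on $\sH^0$, and its inverse is smooth. Hence $\cA$ is a Lipschitz image of a compact subset of $\R^{2n}$, and its upper box-counting dimension is at most $2n$.

By \eqref{F}, and since $F(p)$ is real, $F$ maps positive elements of $\cP_n$ into $\cP_n$. On $\cM_n$ the semiflow is thus given by the ordinary differential equation
\[
p'=F(p)-\langle F(p)\rangle p .
\]
Its linearization at $p=1$ is the restriction of $A$ to $\cP_n\cap\sH^0$, with eigenvalues $\sigma_1,\dots,\sigma_n>0$. So $p=1$ is a source. Every nearby point lies on a bounded entire orbit and hence belongs to $\cA$. The Hausdorff dimension of $\cA$ is therefore at least $2n$.
\end{proof}

\section{Proof of Theorem~\ref{T3}}\label{S4}

We use the following special case of \cite[Theorems~1.5 and 1.6]{MW26}. It corresponds to $q=2$ and a constant operator $A$, for which the additional hypothesis on the spectral projection holds automatically \cite[Remark~1.4]{MW26}.

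\begin{prop}\label{MW}
Let $E_1\hookrightarrow E_0$ be densely embedded Banach spaces with complex interpolation spaces $E_\theta$, and let $A\in\mathcal L(E_1,E_0)$ generate an analytic semigroup on $E_0$. Let $0<\gamma<\beta<\alpha<\xi<1$ with $\alpha=2\xi-1-\gamma$, and let $f:E_\xi\to E_\gamma$ be a bounded quadratic map. For each $u^0\in E_\alpha$, the problem $u'=Au+f(u)$, $u(0)=u^0$, has a unique maximal solution
\[
u\in{\rm C}([0,t^+),E_\alpha)\cap{\rm C}^{\alpha-\beta}([0,t^+),E_\beta)\cap{\rm C}((0,t^+),E_1)\cap{\rm C}^1((0,t^+),E_0)
\]
with $t^{\xi-\alpha}\|u(t)\|_{E_\xi}\to0$ as $t\to0$.

Let $u_*\in E_1$ be an equilibrium, put $A_*:=A+\partial f(u_*)$, and assume:
\begin{itemize}
\item[(N1)] near $u_*$, the equilibria form a finite-dimensional ${\rm C}^2$-manifold in $E_1$ whose tangent space at $u_*$ is $\ker A_*$;
\item[(N2)] $\operatorname{rg}A_*$ is closed and $E_0=\ker A_*\oplus\operatorname{rg}A_*$;
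\item[(N3)] the nonzero spectrum of $A_*$ lies in the open left half-plane.
\end{itemize}
Then $u_*$ is stable in $E_\alpha$. There are $\delta,\omega,K>0$ such that, for $\|u^0-u_*\|_{E_\alpha}<\delta$, the solution is global and some equilibrium $\tilde u$ satisfies
\[
\|u(t)-\tilde u\|_{E_\alpha}+t^{\xi-\alpha}\|u(t)-\tilde u\|_{E_\xi}\le Ke^{-\omega t}\|u^0-u_*\|_{E_\alpha},\qquad t>0 .
\]
\end{prop}

For \eqref{U} we choose
\begin{equation}\label{spaces}
E_\theta:=\sH^{2\theta-3/2},\qquad \gamma=\tfrac14,\quad\beta=\tfrac38,\quad\alpha=\tfrac12,\quad\xi=\tfrac78 .
\end{equation}
Then $E_\alpha=\sH^{-1/2}$, and $f$ maps $E_\xi=\sH^{1/4}\hookrightarrow L_4(\T)$ into $E_\gamma=\sH^{-1}$.

\begin{proof}[Proof of Theorem~\ref{T3}]
Write $N:=N_*$ and $G(u):=Au+f(u)$. The pole equations and the convex potential in step (i) are from \cite{TFH85}. The division of the spectrum into a part tangent to $\cM_N$ and a transversal part appears in \cite{VM00}. We give full arguments because (N1)--(N3) concern the whole spectrum and the algebraic multiplicity of $0$.

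\medskip
\noindent{\bf (i)} We construct $u_*$ and linearize along $\cM_N$. For positive $\psi\in\cP_N$ we have $F(\psi)\in\cP_N$ and
\[
G(-2\nu\psi_x/\psi)=-2\nu\big(F(\psi)/\psi\big)_x ,
\]
so $G$ is tangent to $\cM_N$. Suppose that $\psi$ has $2N$ simple zeros $z_j=x_j+iy_j$ and $\bar z_j$ in $\C/2\pi\Z$, with $y_j>0$. Then $(x_j,y_j)_{j=1}^N$ are local coordinates on $\cM_N$.

The series in \eqref{F} extends holomorphically to the lower half-plane. Hence $F(\psi)=\nu\psi_{xx}-i\psi_x$ at $\bar z_j$. A simple zero moves with velocity $-F(\psi)/\psi_x$. After complex conjugation we find that $G$ is represented by
\begin{equation}\label{ODE}
z_j'=-\nu\sum_{\zeta}\cot\frac{z_j-\zeta}2-i,
\end{equation}
where $\zeta$ runs over the other $2N-1$ zeros.

If all $x_j=0$ and $0<y_1<\dots<y_N$, then \eqref{ODE} reads $x_j'=0$, $y_j'=-\partial_{y_j}W$, with
\[
W:=\sum_j(y_j-\nu\log\sinh y_j)-2\nu\sum_{j<k}\Big(\log\sinh\frac{y_k-y_j}2+\log\sinh\frac{y_k+y_j}2\Big).
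\]
The Hessian of $W$ is positive definite, since $(-\log\sinh)''>0$. Using
\[
-\log\sinh s=-s+\log\frac2{1-e^{-2s}},
\]
we see that $W$ equals $\sum_k(1-\nu(2k-1))y_k$ plus positive terms whose sum blows up at the boundary of the cone $0<y_1<\dots<y_N$. By \eqref{Nstar}, all coefficients $1-\nu(2k-1)$ are positive. Thus $W$ has exactly one critical point in this cone. It defines
\[
\psi_*:=\prod_j(\cosh y_j-\cos x),\qquad u_*:=-2\nu\,\partial_x\psi_*/\psi_* .
\]
The polynomial $F(\psi_*)\in\cP_N$ vanishes at all zeros of $\psi_*$. Comparing the coefficients of $e^{iNx}$ gives $F(\psi_*)=\sigma_N\psi_*$, and so $G(u_*)=0$.

The operator $A_*=\partial G(u_*)$ leaves the tangent space
\[
X:=T_{u_*}\cM_N=\{(\eta/\psi_*)_x\,:\,\eta\in\cP_N\}
\]
invariant and acts on it as the Jacobian of \eqref{ODE}. Since $\sin^2(is)=-\sinh^2s$, the linearized system is
\[
\delta y'=-\partial^2W\,\delta y,\qquad \delta x_j'=-\sum_{k\ne j}c_{jk}(\delta x_j-\delta x_k),
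\]
where
\[
c_{jk}=c_{kj}=\frac\nu2\Big(\sinh^{-2}\frac{y_j-y_k}2+\sinh^{-2}\frac{y_j+y_k}2\Big)>0 .
\]
The Jacobian is therefore symmetric and negative semidefinite. Its kernel is spanned by $\delta x=(1,\dots,1)$, $\delta y=0$, which corresponds to $\partial_xu_*$.

\medskip
\noindent{\bf (ii)} We show that there is no further spectrum in the closed right half-plane. From now on $X$ and $\cP_N$ are complexified. The operator $A_*$ is a lower-order perturbation of $\nu\partial_x^2$. It has compact resolvent, and its generalized eigenfunctions are smooth. We claim that
\begin{equation}\label{claim}
\operatorname{Re}\mu\ge0,\quad v\text{ smooth},\quad\langle v\rangle=0,\quad(A_*-\mu)v\in X\quad\Longrightarrow\quad v\in X .
\end{equation}

Write $v=g_x$ and $\eta:=\psi_*g$, and set
\[
L\eta:=\nu\eta_{xx}+\eta\Lambda\log\psi_*+\psi_*\Lambda g-\sigma_N\eta .
\]
From $F(\psi_*)=\sigma_N\psi_*$ we get $L\eta=\psi_*(\nu g_{xx}+\Lambda g-u_*g_x)$, hence $A_*v=(L\eta/\psi_*)_x$. The hypothesis in \eqref{claim} thus means that $(L-\mu)\eta\in\cP_N$. Applying \eqref{split} to $\log\psi_*$ and to $g$, we obtain
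\[
L\eta=\nu\eta_{xx}-i\eta_x-\sigma_N\eta+\eta\sum_{k\ge1}b_ke^{-ikx}+2\psi_*\sum_{k\ge1}k\,\hat g_{-k}e^{-ikx},
\]
with $b_k$ formed from $\psi_*$. The last term has only frequencies below $N$. Therefore
\[
(\sigma_m-\sigma_N-\mu)\hat\eta_m+\sum_{k\ge1}b_k\hat\eta_{m+k}=0,\qquad m>N .
\]

For large $M$ we have $\inf_{m\ge M}|\sigma_m-\sigma_N-\mu|>\sum_k|b_k|$. Young's inequality then gives $\hat\eta_m=0$ for $m\ge M$. By \eqref{Nstar}, $\sigma_m-\sigma_N-\mu\ne0$ for all $m>N$. Downward induction yields $\hat\eta_m=0$ for all $m>N$. Since $L$ is real, the same argument applies to $\bar\eta$ and $\bar\mu$. Hence $\eta\in\cP_N$, which proves \eqref{claim}.

By \eqref{claim} and induction, every generalized eigenfunction for an eigenvalue $\mu$ with $\operatorname{Re}\mu\ge0$ lies in $X$. By step (i), the only such eigenvalue is $0$. It is algebraically simple, with eigenfunction $\partial_xu_*$. This gives (N2) and (N3).

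\medskip
\noindent{\bf (iii)} Let $P$ be the spectral projection onto $\ker A_*$ and $Q:=1-P$. By the implicit function theorem, the solutions of $QG(u)=0$ near $u_*$ in $E_1$ form a graph over an interval in $\ker A_*$. The smooth curve $s\mapsto u_*(\cdot-s)$ lies on this graph, and $s\mapsto P(u_*(\cdot-s)-u_*)$ is a local diffeomorphism at $0$. Hence all equilibria near $u_*$ in $E_1$ are translates of $u_*$, and (N1) holds.

Proposition~\ref{MW} now gives stability and the asserted estimate, with an equilibrium $\tilde u$ satisfying $\|\tilde u-u_*\|_{E_\alpha}\le(K+1)\delta$. All equilibria lie in $\cA$, which is compact in $E_1$. The topologies of $E_\alpha$ and $E_1$ thus agree on $\cA$. For small $\delta$, it follows that $\tilde u$ is a translate of $u_*$.
\end{proof}

\section{Examples}\label{S5}

We give two further applications of the triangular system.

\subsection{Example (Expanding Flames)}\label{Ex1}
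Let $r(t,x)$ be the radius of an outward propagating front at the polar angle $x$, and let $R(t):=\langle r(t)\rangle$. We consider the model of \cite{FSF94,KOP96} in the form
\begin{equation}\label{EF}
r_t=1+\frac{r_x^2}{2R^2}+\frac{\nu}{R^2}r_{xx}+\frac\kappa R\Lambda r,\qquad \nu,\kappa>0 .
\end{equation}
Its solutions satisfy
\[
R'=1+\frac{\|r_x\|^2}{2R^2},\qquad \frac{\rd}{\rd t}\|r_x\|^2\le\frac{\kappa^2}{2\nu}\|r_x\|^2 .
\]
Smooth initial values with $R(0)>0$ therefore lead to global smooth solutions.

The computations in \cite{FSF94} indicate that $R$ grows superlinearly. Pole solutions do not accelerate in this way, and the acceleration was ascribed to noise in \cite{KOP96}; see also \cite{Jo94}. We show that no solution of \eqref{EF} accelerates.

\begin{thm}\label{T4}
Let $r$ be a smooth solution of \eqref{EF} on $[0,\infty)\times\T$ with $R(0)>0$. Then there is $C>0$ such that
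\[
R(0)+t\le R(t)\le\max_\T r(t)\le t+C(\log t)^2,\qquad t\ge2 .
\]
In particular, $R(t)/t\to1$ as $t\to\infty$.
\end{thm}

\begin{proof}
The lower bound follows from $R'\ge1$. The function $w:=(r-t)/(2\nu)$ solves \eqref{W} with $a=\kappa/R$ and $d=\nu/R^2$. Note that $a^2/d=\kappa^2/\nu$ is constant.

Fix $t\ge2$ and put $Y:=\kappa\log(1+t/R(0))+\log t$. Define
\[
\rho(\tau):=Y\tau^{2/3}\quad\text{on }[0,1],\qquad \rho(\tau):=Y-\int_1^\tau a\quad\text{on }[1,t].
\]
Since $R(\tau)\ge R(0)+\tau$, we have $\rho\ge\log t$ on $[1,t]$.

We apply Lemma~\ref{L2} with $s=0$. On $[1,t]$ we have $a+\rho'=0$, so this interval contributes at most $\kappa^2t/(\nu(t^2-1))$ to $I$. On $[0,1]$ the coefficients are bounded above and below, and $e^{2\rho}-1\ge2\tau^{2/3}\log2$. This interval therefore contributes at most $C(1+Y^2)$, with $C$ independent of $t$. Hence
\[
\log|\psi(t)|_{0,\rho(t)}\le C(\log t)^2 .
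\]
Since $\rho(t)\ge\log2$, the Cauchy--Schwarz inequality gives
\[
\max\psi(t)\le2\sum_{m\ge0}|\hat\psi_m(t)|\le3|\psi(t)|_{0,\rho(t)} .
\]
As $r=t+2\nu\log\psi$, the proof is complete.
\end{proof}

A logarithmic correction is unavoidable. If $\psi(0)$ is a trigonometric polynomial of degree exactly $N$, then \eqref{tri} gives
\[
\hat\psi_N(t)=\hat\psi_N(0)\exp\int_0^t(aN-dN^2).
\]
Together with Theorem~\ref{T4}, this yields $\max r(t)\ge t+2\nu\kappa N\log t-C$.

\subsection{Example (Selection of the Maximal Speed)}\label{Ex2}
We return to \eqref{MS} and show that the largest speed allowed by Theorem~\ref{T1} is robust, also far from $u_*$.

\begin{prop}
Let $\nu$ and $N_*$ be as in Theorem~\ref{T3}. The set of initial slopes $u^0\in\sH^0$ whose front has the asymptotic speed $V_{N_*}$ is open and contains $\cM_{N_*}\setminus\cM_{N_*-1}$.
\end{prop}

\begin{proof}
Normalize $\langle\phi^0\rangle=0$ and let $u^0$ range over a bounded subset of $\sH^0$. By Proposition~\ref{P1} and Theorem~\ref{T0}, the estimates \eqref{comp}--\eqref{tail} hold on $[1,\infty)$ with uniform constants, and $\psi(1)$ is uniformly bounded.

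Fix $\lambda'\in(\sigma_{N_*+1},\sigma_{N_*})$ and choose $Y>0$ with $\sigma_{N_*+1}+Be^{-Y}\le\lambda'$. Lemma~\ref{L1} with $s=1$, $M=N_*+1$, and $\rho(\tau)=Y\min\{\tau-1,1\}$ gives $T_{N_*+1}(t)\le Ce^{\lambda't}$ with a uniform constant. By \eqref{drift}, the limit
\[
\ell_*(u^0):=\lim_{t\to\infty}e^{-\sigma_{N_*}t}\hat\psi_{N_*}(t)
\]
exists uniformly in $u^0$. Hence $\ell_*$ is continuous.

If the speed is $V_{N_*}$, then $N=N_*$, and $\ell_*\ne0$ by \eqref{ell}. Conversely, $\ell_*\ne0$ implies $\sigma_N=\lambda\ge\sigma_{N_*}$, so $N=N_*$. The set in question is thus the open set $\{\ell_*\ne0\}$. On $\cM_{N_*}\setminus\cM_{N_*-1}$ we have $\ell_*=\hat\psi_{N_*}(0)\ne0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{De06} B.~Denet, \emph{Stationary solutions and Neumann boundary conditions in the Sivashinsky equation}, Phys. Rev. E 74 (2006), 036303.

\bibitem{FSF94} L.~Filyand, G.~I. Sivashinsky, and M.~L. Frankel, \emph{On self-acceleration of outward propagating wrinkled flames}, Physica D 72 (1994), 110--118.

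\bibitem{Go94} J.~Goodman, \emph{Stability of the Kuramoto--Sivashinsky and related systems}, Comm. Pure Appl. Math. 47 (1994), 293--306.

\bibitem{GH15} R.~Granero-Belinch\'on and J.~K. Hunter, \emph{On a nonlocal analog of the Kuramoto--Sivashinsky equation}, Nonlinearity 28 (2015), 1103--1133.

\bibitem{GM03} L.~F. Guidi and D.~H.~U. Marchetti, \emph{A comparison analysis of Sivashinsky's type evolution equations describing flame propagation in channels}, Phys. Lett. A 308 (2003), 162--172.

\bibitem{GS90} S.~Gutman and G.~I. Sivashinsky, \emph{The cellular nature of hydrodynamic flame instability}, Physica D 43 (1990), 129--139.

\bibitem{Jo89} G.~Joulin, \emph{On the hydrodynamic stability of curved premixed flames}, J. Physique 50 (1989), 1069--1082.

\bibitem{Jo94} G.~Joulin, \emph{Nonlinear hydrodynamic instability of expanding flames: intrinsic dynamics}, Phys. Rev. E 50 (1994), 2030--2047.

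\bibitem{KOP96} O.~Kupervasser, Z.~Olami, and I.~Procaccia, \emph{Geometry of developing flame fronts: analysis with pole decomposition}, Phys. Rev. Lett. 76 (1996), 146--149.

\bibitem{LC82} Y.~C. Lee and H.~H. Chen, \emph{Nonlinear dynamical models of plasma turbulence}, Phys. Scripta T2 (1982), 41--47.

\bibitem{MW26} B.-V. Matioc and Ch.~Walker, \emph{Linearized stability of non-isolated equilibria of quasilinear parabolic problems in interpolation spaces}, arXiv:2603.03833 (2026).

\bibitem{MS77} D.~M. Michelson and G.~I. Sivashinsky, \emph{Nonlinear analysis of hydrodynamic instability in laminar flames. II. Numerical experiments}, Acta Astronaut. 4 (1977), 1207--1221.

\bibitem{OGKP97} Z.~Olami, B.~Galanti, O.~Kupervasser, and I.~Procaccia, \emph{Random noise and pole dynamics in unstable front propagation}, Phys. Rev. E 55 (1997), 2649--2663.

\bibitem{Ot09} F.~Otto, \emph{Optimal bounds on the Kuramoto--Sivashinsky equation}, J. Funct. Anal. 257 (2009), 2188--2245.

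\bibitem{PSZ09} J.~Pr\"uss, G.~Simonett, and R.~Zacher, \emph{On convergence of solutions to equilibria for quasilinear parabolic problems}, J. Differential Equations 246 (2009), 3902--3931.

\bibitem{Re87} M.~Renardy, \emph{A model equation in combustion theory exhibiting an infinite number of secondary bifurcations}, Physica D 28 (1987), 155--167.

\bibitem{Si77} G.~I. Sivashinsky, \emph{Nonlinear analysis of hydrodynamic instability in laminar flames. I. Derivation of basic equations}, Acta Astronaut. 4 (1977), 1177--1206.

\bibitem{Te97} R.~Temam, \emph{Infinite-Dimensional Dynamical Systems in Mechanics and Physics}, 2nd ed., Springer, New York, 1997.

\bibitem{TFH85} O.~Thual, U.~Frisch, and M.~H\'enon, \emph{Application of pole decomposition to an equation governing the dynamics of wrinkled flame fronts}, J. Physique 46 (1985), 1485--1494.

\bibitem{VM00} D.~Vaynblat and M.~Matalon, \emph{Stability of pole solutions for planar propagating flames. I, II}, SIAM J. Appl. Math. 60 (2000), 679--702 and 703--728.

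\end{thebibliography}

\end{document}
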